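\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\E}{\mathbb{E}}

\title{\textbf{Almost every involutive lattice in a product of two trees is virtually simple}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burger and Mozes constructed simple groups as fundamental groups of complete square complexes. Their examples and the later ones are built around a subcomplex already known to have a non-residually finite group, so they do not tell us whether simplicity is typical. We prove that it is typical for involutive BMW groups, the groups that act simply transitively on the vertices of a product $T_m\times T_n$ of regular trees with all standard generators of order two. If the presentation is chosen uniformly at random, then the type-preserving subgroup, which has index four, is simple with probability tending to one as $\min(m,n)\to\infty$. No relation between $m$ and $n$ is required. We also prove that the random groups of Lazarovich, Levcovitz and Margolis are virtually simple.

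The obstruction to finite quotients is the Bellaterra automaton, whose square complex was shown by Bondarenko and Kivva to have a non-residually finite group. We find its six relations inside the random group, with its two letters represented by words of logarithmic length.

\vspace{0.2cm}\textit{2020 Mathematics Subject Classification}: 20E08, 20E32, 20F65, 20P05
\end{abstract}

\section{Introduction}

A central problem about lattices in products of two trees is to understand their finite quotients. Wise \cite{Wise} found complete square complexes with non-residually finite fundamental groups, and Burger and Mozes \cite{BM2} found ones with simple fundamental groups. Smaller examples are due to Rattaggi \cite{Rat}, Bondarenko and Kivva \cite{BK}, and Radu \cite{Radu}. In each construction of a simple group one starts with a non-residually finite lattice and enlarges it until a normal subgroup theorem applies. The recent work of Amir and Lazarovich \cite{AL} follows this scheme as well. One expects simplicity to be typical (see the discussions in \cite[Section~4]{Cap} and \cite{LLM}), but a lattice chosen at random comes with no such prescribed piece.

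We confirm the expectation for involutive BMW groups. Write $[n]=\{1,\ldots,n\}$. A \textit{pattern} is a partition of the grid $[m]\times[n]$ into \textit{blocks} $\{i,j\}\times\{k,l\}$, where $i=j$ and $k=l$ are allowed. It defines the group
\[
\Gamma=\langle a_1,\ldots,a_m,\,b_1,\ldots,b_n\mid a_i^2,\ b_k^2,\ a_ib_ka_jb_l\ \text{ for each block }\{i,j\}\times\{k,l\}\rangle .
\]
These are all the involutive BMW presentations of degree $(m,n)$. Let $\Gamma^+$ be the kernel of the map $\Gamma\to C_2\times C_2$ that records the parities of the numbers of $a$'s and $b$'s. It is the fundamental group of a complete square complex with four vertices.

\begin{theorem}\label{main}
Choose a pattern on $[m]\times[n]$ uniformly at random. With probability tending to $1$ as $\min(m,n)\to\infty$, the group $\Gamma^+$ is a finitely presented torsion-free simple group, and it is an amalgamated product $F_{m-1}*_{F_{n(m-2)+1}}F_{m-1}$.
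\end{theorem}

For $m=n=8$ this is the shape $F_7*_{F_{49}}F_7$ of the simple groups in \cite{BK}.

The closest earlier work is by Lazarovich, Levcovitz and Margolis \cite{LLM}. They constructed superexponentially many virtually simple BMW groups, and they introduced the following random model for even $n>m^5$. Choose $m$ fixed-point-free involutions of $[n]$, uniformly among the tuples in which no transposition occurs three times. A transposition $(k\,l)$ gives the block $I\times\{k,l\}$, where $I$ indexes the involutions containing it. They proved that the resulting group is hereditarily just-infinite with probability tending to $1$, and left its residual finiteness open.

\begin{theorem}\label{llm}
In this model, $\Gamma$ is virtually simple with probability tending to $1$ as $m\to\infty$.
\end{theorem}

Our proofs use the connection between square complexes and bireversible automata found by Glasner and Mozes \cite{GM}. Bondarenko and Kivva \cite{BK} proved that a bireversible automaton over two letters that generates an infinite group has a square complex with non-residually finite group (see also \cite{CKRW}). One of the two smallest such automata is the Bellaterra automaton. We do not look for its complex as a subcomplex. A random pattern contains many configurations that perform one step of this automaton but leave its three states in the wrong place. It also contains many relations $a_ib_ka_i=b_l$, and expansion allows us to use them to carry the three states back. The uniform distribution is made tractable by one counting inequality, Lemma~\ref{cell}, which holds on every subset of the grid.

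The method needs the involutions. It does not apply to random torsion-free complexes with one vertex, and it does not settle the question from \cite{BK} of which individual bireversible automata give residually finite groups.

Section~\ref{s2} gives the criterion for non-residual finiteness, and Section~\ref{s3} contains the estimates for random patterns. In Section~\ref{s4} we verify the criterion and prove Theorem~\ref{llm}. Theorem~\ref{main} is proved in Section~\ref{s5}.

\section{Automata and square complexes}\label{s2}

\subsection{Patterns and lattices}

The following facts are standard; see \cite[Section~4]{Cap} and \cite{LLM}. The group $\Gamma$ of a pattern acts simply transitively on the vertices of $T_m\times T_n$. The subgroups generated by the $a_i$ and by the $b_k$ are free products of groups of order two, and $\Gamma^+$ is torsion-free.

If the cell $(i,k)$ lies in the block $\{i,j\}\times\{k,l\}$, put $\alpha_i(k)=l$ and $\beta_k(i)=j$. Thus row $i$ carries an involution $\alpha_i$ of $[n]$, and column $k$ carries an involution $\beta_k$ of $[m]$. (We count the identity as an involution.) The groups $\langle\alpha_i\rangle$ and $\langle\beta_k\rangle$ are the local actions of $\Gamma$ on the two trees.

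\begin{theorem}[{Burger and Mozes \cite[Section~3.3]{BM1}, \cite[Proposition~1.2, Theorem~4.1]{BM2}}]\label{nst}
Let $m,n\ge6$. Suppose that the local actions contain $\Alt(n)$ and $\Alt(m)$, and that $\Gamma$ is not virtually a direct product of two free groups. Then $\Gamma$ is hereditarily just-infinite: every nontrivial normal subgroup of a finite index subgroup of $\Gamma$ has finite index.
\end{theorem}

A block is a \textit{single} cell, a \textit{horizontal domino} in one row, a \textit{vertical domino} in one column, or a \textit{square} of four cells. A cell is \textit{flat} if its block lies in one row. For a flat cell $(i,k)$ we have
\[
a_ib_ka_i=b_{\alpha_i(k)}.
\]
By a \textit{triple} we mean an ordered triple of distinct columns. A \textit{move} applies some $\alpha_i$ to a triple whose three cells in row $i$ are flat. Two triples are \textit{linked} if a sequence of moves joins them. In that case one element of $\langle a_1,\ldots,a_m\rangle$ conjugates the three generators $b_k$ indexed by the first triple to those indexed by the second, in order.

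\subsection{The Bellaterra automaton}

The Bellaterra automaton has states $s_1,s_2,s_3$ and letters $x_0,x_1$. We write an arrow $s\xrightarrow{x|y}t$ as the relation $sx=yt$:
\begin{equation}\label{bell}
\begin{aligned}
s_1x_0&=x_1s_2,&\quad s_2x_0&=x_0s_1,&\quad s_3x_0&=x_0s_3,\\
s_1x_1&=x_0s_2,& s_2x_1&=x_1s_3,& s_3x_1&=x_1s_1.
\end{aligned}
\end{equation}
As transformations of binary words, the states freely generate $C_2*C_2*C_2$ (Muntyan and Savchuk, see \cite[Section~1.10]{Nek}). In particular, $s_1s_2$ acts with infinite order.

\begin{definition}
A \textit{gate} consists of two distinct rows $i,j$ and six distinct columns $k,l,p,q,p',q'$ such that
\[
\{i,j\}\times\{k,l\},\quad \{i\}\times\{p,p'\},\quad\{i\}\times\{q,q'\},\quad\{j\}\times\{p,q'\},\quad\{j\}\times\{q,p'\}
\]
are blocks. It is \textit{closed} if $(l,p',q')$ is linked to $(p,k,q)$.

A \textit{hexagon} in rows $i,j$ consists of six distinct columns $u_s,v_s$, $s\in\mathbb{Z}/3$, such that all $\{i\}\times\{u_s,v_s\}$ and $\{j\}\times\{v_s,u_{s+1}\}$ are blocks. A closed gate is \textit{$\delta$-strong} if its rows contain a hexagon for which $(u_0,u_1,u_2)$ is linked to at least $\delta n^3$ triples.
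\end{definition}

The first part of the next statement is a direct version, for this automaton, of the argument of \cite{BK}.

\begin{proposition}\label{gate}
Let $\phi$ be a homomorphism from $\Gamma$ to a finite group.
\begin{enumerate}
\item If the pattern has a closed gate in rows $i,j$, then $\phi(a_ia_j)^4=1$. Hence $\Gamma$ is not residually finite.
\item If it has a $\delta$-strong gate, then at least $\delta n$ of the generators $b_k$ have the same image under $\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since the gate is closed, there is $r\in\Gamma$ with $b_lr=rb_p$, $b_{p'}r=rb_k$ and $b_{q'}r=rb_q$. The blocks of the gate give
\[
\begin{aligned}
b_ka_i&=a_jb_l,&\quad b_pa_i&=a_ib_{p'},&\quad b_qa_i&=a_ib_{q'},\\
b_ka_j&=a_ib_l,& b_pa_j&=a_jb_{q'},& b_qa_j&=a_jb_{p'}.
\end{aligned}
\]
Therefore the elements $s_1=b_k$, $s_2=b_p$, $s_3=b_q$, $x_0=a_ir$, $x_1=a_jr$ satisfy (\ref{bell}). Put $z=a_ia_j$, an element of infinite order. The same relations show that $s_1zs_1=z^{-1}$ and that conjugation by $z$ exchanges $s_2$ and $s_3$. So $s_2$ and $s_3$ commute with $z^2$.

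Let $e$ be the order of $\phi(\Gamma)$ and put $g=(s_1s_2)^e$. Then $\phi(g)=1$, but $g$ moves some binary word. Take a shortest such word and delete its last letter, obtaining a word $w$. Applying (\ref{bell}) gives $gw=wg'$ in $\Gamma$, where $g'$ is a word in the states that exchanges the two letters. Only $s_1$ exchanges the letters, so it occurs in $g'$ an odd number of times. Hence $g'$ conjugates $z^2$ to $z^{-2}$. Since $\phi(g')=1$, we get $\phi(z)^4=1$.

For a hexagon in rows $i,j$ we have $z^{-1}b_{u_s}z=b_{u_{s+1}}$. As $4\equiv1\pmod 3$, the three elements $b_{u_s}$ have the same image. The same then holds for every triple linked to $(u_0,u_1,u_2)$. If at most $t$ generators $b_k$ share any one image, there are at most $nt^2$ such triples. Thus $nt^2\ge\delta n^3$, and $t\ge\delta n$.
\end{proof}

\section{Random patterns}\label{s3}

Exchanging the two trees if necessary, we assume $m\le n$. \textit{With high probability} means with probability tending to $1$ as $m\to\infty$, uniformly in $n\ge m$. We take $m$ large throughout.

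Let $I(d)$ be the number of involutions of $d$ points. The recursion $I(d)=I(d-1)+(d-1)I(d-2)$ gives by induction
\[
\sqrt d\le I(d)/I(d-1)\le\sqrt d+1.
\]
So a uniform involution of $d$ points fixes a given point with probability at most $d^{-1/2}$. For fixed $t$, it contains $t$ given disjoint transpositions with probability $(1+o(1))d^{-t}$.

For $X\subset[m]\times[n]$, let $Z(X)$ be the number of partitions of $X$ into blocks. Consider a uniform such partition, and let $D_i\subset[n]$ be the set of positions of the flat cells in row $i$. We use the following observation.
\begin{itemize}
\item[$(*)$] Given the blocks that meet two rows, the remaining blocks are the cycles of independent uniform involutions of the sets $D_i$. The same holds with rows and columns exchanged.
\end{itemize}

\begin{lemma}\label{cell}
Consider a uniform partition of $X\subset[m]\times[n]$ into blocks.
\begin{enumerate}
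\item Each horizontal or vertical domino contained in $X$ is a block with probability at least $1/(16n)$.
\item Let $(i,k)\in X$, suppose that row $i$ has at least $4n/5$ cells in $X$, and let $Y$ be a set of at most $t\le n/2$ columns. The block of $(i,k)$ is a domino $\{i\}\times\{k,l\}$ with $l\notin Y$, except with probability at most
\[
\min\bigl\{63/64,\ 24\sqrt{m/n}+64t/n\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(i,k)$ be any cell of $X$ and put $X'=X\setminus\{(i,k)\}$. In a uniform partition of $X'$, let $\sigma$ and $\tau$ be the numbers of singles in row $i$ and in column $k$. Let $\rho$ be the number of pairs $(j,l)$ for which $(j,k)$, $(i,l)$ and $(j,l)$ are all singles. A partition of $X$ is obtained uniquely from one of $X'$ by joining $(i,k)$ to zero, one or three singles. Hence
\begin{equation}\label{ratio}
Z(X)/Z(X')=1+\E\sigma+\E\tau+\E\rho,
\end{equation}
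and the four terms correspond to the four shapes of the block of $(i,k)$.

By $(*)$ we have $\E\sigma\le\sqrt n$ and $\E\tau\le\sqrt m$. Given that $(j,k)$ is a single, the rest is a uniform partition of $X'\setminus\{(j,k)\}$. By $(*)$ again, the expected number of columns in which rows $i$ and $j$ both have a single is then at most $1$, because $|D_i\cap D_j|\le\sqrt{|D_i||D_j|}$. Thus $\E\rho\le\E\tau$, and
\begin{equation}\label{four}
Z(X)\le4\sqrt n\,Z(X').
\end{equation}
This holds for every $X$. Applying it twice proves the first item.

In the second item at least $n/4$ columns $l$ are available, which gives the bound $63/64$. By (\ref{four}), each cell of $X'$ is a single with probability at least $1/(4\sqrt n)$. So $\E\sigma\ge\sqrt n/8$ whenever row $i$ has at least $n/2$ cells in $X'$, and then (\ref{ratio}) gives $Z(X')/Z(X)\le8/\sqrt n$. Applied to $X'$ in place of $X$, this also shows that each cell of $X'$ in row $i$ is a single with probability at most $8/\sqrt n$. By (\ref{ratio}), the exceptional probability is at most
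\[
\frac8{\sqrt n}\Bigl(1+2\sqrt m+\frac{8t}{\sqrt n}\Bigr)\le24\sqrt{m/n}+64t/n.\qedhere
\]
\end{proof}

We shall examine a uniform pattern step by step. To \textit{reveal} a cell is to learn its block. Given the revealed blocks, the rest of the pattern is a uniform partition of the uncovered cells, so Lemma~\ref{cell} applies at every step. An uncovered cell is \textit{fresh} if at most a tenth of its row and at most a tenth of its column are covered. If at most $\kappa mn$ cells are covered, then at most $21\kappa mn$ cells fail to be fresh. We fix $\varepsilon=10^{-3}$.

\begin{lemma}\label{dense}
With high probability a uniform pattern has at least $c_0mn$ flat cells, where $c_0=10^{-5}$.
\end{lemma}

\begin{proof}
Reveal $\lceil\varepsilon mn\rceil$ fresh cells in succession. Given the past, each is flat with probability at least $1/64$. So the number of flat cells dominates a binomial variable with mean at least $\varepsilon mn/64$.
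\end{proof}

\section{Residual finiteness of random groups}\label{s4}

We need one result on random permutations. For every $\lambda>0$ there is $K$ with the following property. With probability tending to $1$ as $n\to\infty$, the $2K$-regular Schreier graph of $K$ independent uniform permutations of $[n]$, acting on triples, has second largest eigenvalue at most $2K\lambda$. This is due to Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST}; the sharp bound $2\sqrt{2K-1}+o(1)$ is proved in \cite{CGTH}.

\begin{lemma}\label{trial}
For every $c>0$ there are $K$, $\delta>0$ and $c'>0$ such that the following holds for large $n$. Let $D,D',D_1,\ldots,D_K\subset[n]$ satisfy $|D\cap D'\cap D_r|\ge cn$ for all $r$. Let $\alpha,\alpha',\alpha_1,\ldots,\alpha_K$ be independent uniform involutions of these sets. With probability at least $c'$ there are twelve distinct columns $k,l,p,q,p',q',u_s,v_s$ such that:
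\begin{enumerate}
\item $\alpha$ contains $(k\,l)$, $(p\,p')$, $(q\,q')$ and all $(u_s\,v_s)$;
\item $\alpha'$ contains $(k\,l)$, $(p\,q')$, $(q\,p')$ and all $(v_s\,u_{s+1})$;
\item the triples $(l,p',q')$, $(p,k,q)$ and $(u_0,u_1,u_2)$ belong to a set of at least $\delta n^3$ triples, any two of which are joined by $O(\log n)$ steps, each step applying some $\alpha_r$ to a triple in $D_r$.
\end{enumerate}
The same holds for uniform fixed-point-free involutions of $[n]$, with $n$ even.
\end{lemma}

\begin{proof}
Put $\Omega=D\cap D'$, $M=n(n-1)(n-2)$, $\eta=c^6/3000$ and $\lambda=\eta/13$. Choose $K$ for this $\lambda$ as above.

We first construct the set of triples from $\alpha_1,\ldots,\alpha_K$. Choose disjoint sets $X_r,Y_r\subset\Omega\cap D_r$ of size $\lfloor cn/2\rfloor$. The number of points of $X_r$ sent into $Y_r$ by $\alpha_r$ has mean at least $(1+o(1))c^2n/4$, and its variance is negligible compared with the square of its mean. The same is true for a uniform permutation $\pi_r$ of $[n]$. So with probability $1-o(1)$ both numbers are at least $h=\lfloor c^2n/10\rfloor$.

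In either case choose $h$ of these points at random and restrict the map to them. By invariance under $\Sym(X_r)\times\Sym(Y_r)$, the result is a uniform partial bijection of size $h$ from $X_r$ to $Y_r$. We may therefore couple $\alpha_r$ with $\pi_r$, independently for different $r$, so that with probability $1-o(1)$ they share such a partial bijection.

In the Schreier graph of the $\pi_r$, the shared maps give $Kh(h-1)(h-2)\ge2\eta KM$ edges between triples in $\Omega$. Each of these edges is a step as in item~3. Any $\eta KM$ of them contain a nonempty subgraph of minimum degree at least $\eta K$, obtained by repeatedly deleting vertices of smaller degree. Let $P$ be a nonempty set of vertices of this subgraph, and let $P'$ consist of $P$ and its neighbours in the subgraph. The eigenvalue bound, applied to the indicator function of $P'$, gives
\[
\eta K|P|\le2K|P'|\bigl(|P'|/M+\lambda\bigr).
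\]
If $|P|\le\lambda M$ and $|P'|\le2|P|$, this implies $\eta\le12\lambda$, which is false. Hence balls in the subgraph double in size until they have more than $\lambda M$ vertices. With probability $1-o(1)$ we obtain a ball $B$ of radius $O(\log n)$ containing at least $\delta n^3$ triples in $\Omega$, where $\delta=\eta/14$.

Now let $W$ count the $12$-tuples satisfying items~1 and~2. Then
\[
\E W=(1+o(1))\,|\Omega|^{12}/(|D||D'|)^6\ge c^{12}/2 .
\]
Such a tuple describes three components of the graph formed by $\alpha$ and $\alpha'$, namely alternating cycles of lengths $2$, $4$ and $6$. Distinct components are disjoint. A fixed union of alternating cycles with $v$ vertices has expected number of labelled copies at most $(1+o(1))|\Omega|^v/(|D||D'|)^{v/2}\le1+o(1)$. Therefore $\E W^2=O(1)$, and the probability that $W>0$ is bounded away from zero by the Cauchy--Schwarz inequality.

If $W>0$, choose one of the tuples uniformly. By invariance under $\Sym(\Omega)$ it is a uniform tuple of distinct points of $\Omega$, and it is independent of $B$. The three triples in item~3 have disjoint entries, so they all lie in $B$ with probability at least $\delta^3/2$.

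We used only independence, symmetry, and the probability of containing finitely many given transpositions. So the proof also applies to fixed-point-free involutions.
\end{proof}

\begin{proposition}\label{exists}
There is an absolute constant $\delta>0$ such that with high probability a uniform pattern has a $\delta$-strong gate.
\end{proposition}

\begin{proof}
Take $K,\delta,c'$ from Lemma~\ref{trial} for $c=c_0^3/18$. Call a pair of blocks $\{i\}\times\{k,l\}$, $\{j\}\times\{k,l\}$ \textit{useful} if merging them produces a pattern in which the new square belongs to a $\delta$-strong gate. We first show that, for every fixed $U$, there are at least $U$ useful pairs with high probability.

Condition on the blocks that meet two rows. By Lemma~\ref{dense} we may assume $\sum_i|D_i|\ge c_0mn$. After the removal of any bounded number of rows, the remaining $m'$ rows have at least $c_0m'n/2$ flat cells. By convexity, these rows satisfy
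\[
\sum_{i,j,r}|D_i\cap D_j\cap D_r|\ge n(c_0m'/2)^3.
\]
Terms with a repeated index contribute $O(m^2n)$. So for some $i\ne j$ the sum over $r\ne i,j$ is at least $c_0^3m'n/9$, and at least $cm'\ge K$ of these rows $r$ satisfy $|D_i\cap D_j\cap D_r|\ge cn$.

We can thus choose any fixed number of disjoint groups of $K+2$ rows, each satisfying the hypothesis of Lemma~\ref{trial}. By $(*)$ the groups are independent. Each gives a useful pair with probability at least $c'$, since the merging does not affect the other $K$ rows of the group. This proves the claim.

Let $\mathcal B$ be the set of patterns with at least $U$ useful pairs and no $\delta$-strong gate. Merge a useful pair in a member of $\mathcal B$. Merging creates no new flat blocks and no new links. Hence every $\delta$-strong gate of the resulting pattern uses the new square, as otherwise it would be a $\delta$-strong gate of the original pattern. So the resulting pattern determines the new square, and with it the original pattern. It follows that $U|\mathcal B|$ is at most the total number of patterns. The probability of having no $\delta$-strong gate is therefore at most $1/U+o(1)$, and $U$ is arbitrary.
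\end{proof}

\begin{proof}[Proof of Theorem~\ref{llm}]
For $m$ independent fixed-point-free involutions, the probability that some transposition occurs three times is $O(m^3/n)=o(1)$. So we may work with independent involutions.

Apply Lemma~\ref{trial} to a group of $K+2$ of them, with one modification. With probability $1-o(1)$ at most $\sqrt n$ transpositions occur in two of $\alpha_1,\ldots,\alpha_K$, and we discard the edges that use them before constructing $B$. At least $\eta KM$ edges remain, so the proof is unaffected. On success we have five distinct transpositions on the columns $k,l,p,q,p',q'$, and a path in $B$ of length $O(\log n)$ from $(l,p',q')$ to $(p,k,q)$. We choose the path as a function of $B$, its edges and these six columns.

This is a closed gate unless one of the transpositions involved also occurs in an unintended row. There are three ways in which that could happen.
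\begin{itemize}
\item A row outside the group contains one of them. By independence this has probability $O(m\log n/n)$.
\item Some $\alpha_r$ contains one of the five transpositions. This has probability $O(1/n)$.
\item One of $\alpha,\alpha'$ contains a transposition of the path that avoids the six columns. Given those columns, the distribution of $(\alpha,\alpha')$ is invariant under permutations of the others. So this has probability $O(\log n/n)$.
\end{itemize}
All three probabilities tend to zero. Using an arbitrarily large fixed number of disjoint groups, we find a closed gate with high probability.

By Proposition~\ref{gate}, the intersection $\Gamma_0$ of all finite index subgroups of $\Gamma$ is then nontrivial. By \cite{LLM}, $\Gamma$ is hereditarily just-infinite with high probability. Hence $\Gamma_0$ has finite index. It has no proper subgroup of finite index, so it is simple.
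\end{proof}

\section{Simple groups}\label{s5}

\subsection{The local actions}

As in Dixon's theorem \cite{Dix}, we exclude intransitive, imprimitive and primitive subgroups in turn. We use two facts. A primitive subgroup of $\Sym(N)$ not containing $\Alt(N)$ has order less than $50N^{\sqrt N}$ \cite{Mar}. There are at most $N^{O(\log N)}$ conjugacy classes of primitive subgroups of $\Sym(N)$ \cite{PS}, and hence at most $N^{2N}$ such subgroups for large $N$.

To treat both local actions together, let \textit{lines} be either the rows or the columns. There are $L$ lines of length $N$, where $(L,N)=(m,n)$ or $(n,m)$, and each carries an involution $\gamma$ of $[N]$. For $1\le t\le N/2$ put
\[
\theta(t)=\begin{cases}
\min\bigl\{1-2^{-12},\ 48\sqrt{m/n}+128t/n\bigr\}&\text{for rows},\\
1-2^{-12}m/n&\text{for columns}.
\end{cases}
\]
For large $m$ and all such $t$,
\begin{equation}\label{theta}
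\theta(t)^{\varepsilon L}\le(t/N)^{10}.
\end{equation}
Indeed, the left side is at most $\exp(-2^{-12}\varepsilon m)\le e^{-10\sqrt m}$. This suffices unless $N/t>e^{\sqrt m}$, which can happen only for rows. In that case $n/t\ge m^2$, so $\theta(t)\le176(t/n)^{1/4}\le(t/n)^{1/5}$.

\begin{lemma}\label{alt}
With high probability the local actions of a uniform pattern contain $\Alt(n)$ and $\Alt(m)$.
\end{lemma}

\begin{proof}
Consider an uncovered cell at position $x$ of a line, with at most a fifth of its row and of its column covered. Let $Y\subset[N]$ have at most $t\le N/2$ elements. A \textit{test} reveals this cell, and it is \textit{passed} if $\gamma(x)\in Y$. For rows, Lemma~\ref{cell}(2) bounds the probability of passing. For columns, at least $m/4$ vertical dominoes would fail the test, so it fails with probability at least $m/(64n)$ by Lemma~\ref{cell}(1). In both cases it is passed with probability at most $\theta(t)$.

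\textit{Invariant sets.} Fix $J\subset[N]$ of size $s$, where $1\le s\le N/2$. Make $\lceil\varepsilon Ls\rceil$ tests with $Y=J$, on fresh cells whose position is in $J$. Such cells exist as long as at most $16\varepsilon Ls$ cells are covered. Indeed, at most $80\varepsilon L$ lines and at most $160\varepsilon s$ transversal lines are then more than a tenth covered, so at most $256\varepsilon Ls$ of the $Ls$ cells in question are not fresh.

By (\ref{theta}), $J$ is invariant with probability at most $(s/N)^{10s}$. Since $\binom Ns\le(N/s)^{3s}$, the probability of intransitivity is at most $\sum_{1\le s\le N/2}(s/N)^{7s}=o(1)$.

\textit{Invariant partitions.} Fix a partition of $[N]$ into $r\ge2$ parts of size $t\ge2$. We make $\lceil\varepsilon LN\rceil$ steps, each revealing at most two cells. At most $16\varepsilon LN$ cells become covered, so more than half of all cells stay fresh. At each step we can therefore choose two fresh cells on one line whose positions $x,x'$ lie in the same part. Reveal the first. If $\gamma(x)\ne x'$, test the second, taking for $Y$ the part that contains $\gamma(x)$. A failed test shows that the partition is not invariant.

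For rows, apply Lemma~\ref{cell}(2) to both cells, with $Y=\{x'\}$ for the first. For columns, the first cell is flat with probability at least $1/64$, and then $\gamma(x)=x\ne x'$. In either case a step produces no failed test with probability at most $\theta(t)$. By (\ref{theta}), the partition is invariant with probability at most $r^{-10N}$. There are at most $r^N$ partitions with $r$ parts, and the sum over $r$ is $o(1)$.

\textit{Primitive groups.} Fix a primitive group $H$ not containing $\Alt(N)$, and reveal $\lceil2\varepsilon LN\rceil$ fresh cells. For each line, record the elements of $H$ that agree with $\gamma$ at the positions chosen so far on that line. If $\gamma\in H$, they form a coset of a pointwise stabilizer.

If all recorded elements have the same value at the next position, the step is a test with $t=1$. Otherwise it divides the size of the coset by at least two. There are at most $L\log_2|H|\le\varepsilon LN$ steps of the second kind. Thus, if all the involutions belong to $H$, at least $\varepsilon LN$ tests are passed. This has probability at most $N^{-10N}$, and there are at most $N^{2N}$ choices of $H$.
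\end{proof}

\subsection{The finite quotients}

One more lemma identifies all finite quotients.

\begin{lemma}\label{spread}
Fix $\delta>0$. With high probability, for every proper subset $J\subset[n]$ with $|J|\ge\delta n$, some row of a uniform pattern contains both a horizontal domino with two columns in $J$ and a horizontal domino with exactly one column in $J$.
\end{lemma}

\begin{proof}
Suppose first that $s=n-|J|\le n/2$. We make $\lceil\varepsilon ms\rceil$ steps. In each, reveal a fresh cell whose column is outside $J$, and then an uncovered cell of the same row whose column is in $J$. The fresh cell exists by the count in the first case of Lemma~\ref{alt}. The step succeeds if both blocks are horizontal dominoes whose other column is in $J$. By Lemma~\ref{cell}(2) with $Y=[n]\setminus J$, it fails with probability at most $\theta(s)$, where $\theta$ is taken for rows. The union bound over $J$ is the same as for invariant sets.

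Now suppose that $\delta n\le|J|<n/2$. We make $\lceil\delta mn/100\rceil$ steps, each revealing two cells. At most $\delta mn/10$ cells become covered, so there is always a row with at most $\delta n/10$ covered cells. In such a row reveal, one after the other, two uncovered cells with columns in $J$. By Lemma~\ref{cell}(1), the first block is a horizontal domino inside $J$ with probability at least $\delta/32$. Given the first block, the second is a horizontal domino leaving $J$ with probability at least $1/64$. All steps fail with probability at most $(1-\delta/2048)^{\delta mn/100}=o(2^{-n})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
With high probability the conclusions of Proposition~\ref{exists} and of Lemmas~\ref{alt} and~\ref{spread} all hold. Assume that they do, and let $\phi$ be a homomorphism from $\Gamma$ to a finite group.

By Proposition~\ref{gate}, there is an element $b$ such that $J=\{k:\phi(b_k)=b\}$ has at least $\delta n$ elements. Suppose that $J\ne[n]$, and take the row $i$ given by Lemma~\ref{spread}. Its domino inside $J$ shows that $\phi(a_i)$ commutes with $b$. For its domino $\{i\}\times\{k,l\}$ with $k\in J$ and $l\notin J$ we then get $\phi(b_l)=\phi(a_i)b\phi(a_i)=b$, a contradiction. Thus $J=[n]$.

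The defining relations now give $\phi(a_j)=b\phi(a_i)b$ whenever $j=\beta_k(i)$. Some row has a flat cell, so some $\phi(a_i)$ commutes with $b$. Since the $\beta_k$ generate a transitive group, all $\phi(a_j)$ are equal and commute with $b$. Hence $\phi$ is trivial on $\Gamma^+$, and $\Gamma^+$ is contained in every finite index subgroup of $\Gamma$.

In particular, $\Gamma$ is not virtually a product of free groups. By Theorem~\ref{nst}, every nontrivial normal subgroup of $\Gamma^+$ has finite index, so it equals $\Gamma^+$. Thus $\Gamma^+$ is simple.

Finally, $\Gamma^+$ acts on $T_n$ with two orbits of vertices. Its vertex stabilizers are conjugate in $\Gamma$ to the group of words of even length in the $a_i$, which is free of rank $m-1$. This group acts transitively on the $n$ adjacent edges, because its image contains $\Alt(n)$. So the quotient graph is a single edge. The edge group has index $n$ in each vertex group, and therefore has rank $n(m-2)+1$. The same argument on $T_m$ gives the decomposition with $m$ and $n$ exchanged, which covers the case $m>n$.
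\end{proof}

The proof depends on a positive proportion of the cells being flat. We have no substitute for this property in a random torsion-free complex with one vertex.

\begin{question}
Is the fundamental group of a uniformly random complete $\mathcal{VH}$ complex with one vertex virtually simple with probability tending to one, as both degrees tend to infinity?
\end{question}

\begin{thebibliography}{99}
\bibitem{AL} M.~Amir, N.~Lazarovich, Simple lattices in products of Davis complexes, arXiv:2605.09493.
\bibitem{BK} I.~Bondarenko, B.~Kivva, Automaton groups and complete square complexes, arXiv:1707.00215.
\bibitem{BM1} M.~Burger, S.~Mozes, Groups acting on trees: from local to global structure, \textit{Publ. Math. IH\'ES} 92 (2000), 113--150.
\bibitem{BM2} M.~Burger, S.~Mozes, Lattices in product of trees, \textit{Publ. Math. IH\'ES} 92 (2000), 151--194.
\bibitem{Cap} P.-E.~Caprace, Finite and infinite quotients of discrete and indiscrete groups, in \textit{Groups St Andrews 2017 in Birmingham}, Cambridge Univ. Press, 2019.
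\bibitem{CKRW} P.-E.~Caprace, P.~Kropholler, C.~Reid, J.~Wilson, On the residual and profinite closures of commensurated subgroups, \textit{Math. Proc. Cambridge Philos. Soc.} 169 (2020).
\bibitem{CGTH} C.-F.~Chen, J.~Garza-Vargas, J.~Tropp, R.~van Handel, A new approach to strong convergence, arXiv:2405.16026.
\bibitem{Dix} J.~Dixon, The probability of generating the symmetric group, \textit{Math. Z.} 110 (1969), 199--205.
\bibitem{FJRST} J.~Friedman, A.~Joux, Y.~Roichman, J.~Stern, J.-P.~Tillich, The action of a few permutations on $r$-tuples is quickly transitive, \textit{Random Structures Algorithms} 12 (1998), 335--350.
\bibitem{GM} Y.~Glasner, S.~Mozes, Automata and square complexes, \textit{Geom. Dedicata} 111 (2005), 43--64.
\bibitem{LLM} N.~Lazarovich, I.~Levcovitz, A.~Margolis, Counting lattices in products of trees, \textit{Comment. Math. Helv.} 98 (2023).
\bibitem{Mar} A.~Mar\'oti, On the orders of primitive groups, \textit{J. Algebra} 258 (2002), 631--640.
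\bibitem{Nek} V.~Nekrashevych, \textit{Self-similar groups}, Amer. Math. Soc., 2005.
\bibitem{PS} L.~Pyber, A.~Shalev, Asymptotic results for primitive permutation groups, \textit{J. Algebra} 188 (1997), 103--124.
\bibitem{Radu} N.~Radu, New simple lattices in products of trees and their projections, \textit{Canad. J. Math.} 72 (2020).
\bibitem{Rat} D.~Rattaggi, \textit{Computations in groups acting on a product of trees: normal subgroup structures and quaternion lattices}, PhD thesis, ETH Z\"urich, 2004.
\bibitem{Wise} D.~Wise, Complete square complexes, \textit{Comment. Math. Helv.} 82 (2007), 683--724.
\end{thebibliography}

\end{document}
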